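\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Cohomology with coefficients in symmetric spaces]{Cohomology with coefficients in noncommutative symmetric spaces and preduals vanishes in all positive degrees}
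\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA$ be a $C^*$-subalgebra of a semifinite von Neumann algebra $\cM$, and let $E(\cM,\tau)$ be a strongly symmetric space of $\tau$-compact operators with the Levi property. Huang and Sukochev proved that $H^1(\cA,E(\cM,\tau))=0$. We prove, under the same hypotheses, that $H^n(\cA,E(\cM,\tau))=0$ for every $n\ge1$. We also prove that $H^n(\cA,\cM_*)=0$ for every $n\ge1$ when $\cM$ is an arbitrary von Neumann algebra. This extends the derivation theorem of Bader, Gelander and Monod to all degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cA$ be a $C^*$-algebra and $X$ a Banach $\cA$-bimodule. Denote by $C^n(\cA,X)$ the space of bounded $n$-linear maps $\cA^n\to X$, with $C^0(\cA,X)=X$, and put
\begin{align*}
(\partial\phi)(x_0,\dots,x_n)={}&x_0\phi(x_1,\dots,x_n)+\sum_{j=1}^n(-1)^j\phi(x_0,\dots,x_{j-1}x_j,\dots,x_n)\\
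&+(-1)^{n+1}\phi(x_0,\dots,x_{n-1})x_n .
\end{align*}
The cohomology groups of this complex are the bounded Hochschild groups $H^n(\cA,X)$ \cite{SS}. The equality $H^1(\cA,X)=0$ says that all derivations from $\cA$ into $X$ are inner.

Suppose that $\cA$ lies in a von Neumann algebra $\cM$. Bader, Gelander and Monod \cite{BGM} showed that $H^1(\cA,\cM_*)=0$. For semifinite $\cM$, Huang and Sukochev \cite[Theorem 4.8]{HS} obtained $H^1(\cA,E(\cM,\tau))=0$ for every strongly symmetric space of $\tau$-compact operators with the Levi property, and they showed that this property cannot be omitted. Gao, Huang, Xu and Zhu \cite{GHXZ} have since treated derivations into Haagerup $L_p$-spaces and into many quasi-Banach symmetric spaces. None of these results restricts $\cA$, and all of them concern degree one.

The classical results in higher degrees do restrict $\cA$. They cover, for example, hyperfinite algebras with dual normal coefficients \cite{JKR}, and the module $\cA^*$ when $\cA$ is nuclear or has no bounded traces \cite{CS}. A recent preprint of OpenAI \cite{OAI} proves the Kadison--Ringrose conjecture, $H^n(\cM,\cM)=0$. This suggests the following question.

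\begin{question}\label{q}
Do the theorems of Huang--Sukochev and of Bader--Gelander--Monod hold in every degree $n\ge1$, for an arbitrary $C^*$-subalgebra $\cA$ of $\cM$?
\end{question}

Theorem \ref{main} answers both parts of Question \ref{q} affirmatively. The cochains are only assumed to be bounded, and the coefficient space need not be reflexive or a dual space. The theorem applies to $L_1$, to the trace class, to $L_{p,1}$ and $L_{p,\infty}$ for $1<p<\infty$, and to preduals of type III algebras.

As in \cite{OAI}, we average a cocycle along a random walk on the unitary group and prove a Liouville theorem for the resulting harmonic map. That strategy is taken from \cite{OAI}, and it goes back to the use of Poisson boundaries in the bounded cohomology of groups \cite{BM}. The Liouville theorem of \cite{OAI} concerns maps $\cN\to\cN$ of one variable. Its analogue for maps $\cN\to L_2(\cN)$ would produce a conditional expectation of $B(L_2(\cN))$ onto $\cN$, so it fails for non-injective $\cN$. We therefore average in all the variables, and we use no result of \cite{OAI}.

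The new step is to evaluate a harmonic cochain at $(V,V^*,V,\dots)$, where $V$ is a long product of random unitaries close to $\mathbf 1$. Each factor is chosen so that it contributes a prescribed mixed difference of the cochain. These contributions add up, and boundedness forces the mixed difference to vanish. Section \ref{s:diag} contains the calculus needed to identify the contributions; it is modelled on the non-crossing pairings of free probability. The mixed differences are treated in Section \ref{s:van}, and the main theorem is proved in Section \ref{s:main}.

\section{Preliminaries}

We write $\cU(A)$ for the unitary group of a unital $C^*$-algebra $A$. The following three results are used.

\begin{itemize}
\item[(G)] If $\mathfrak b$ is a bounded bilinear form on a pair of $C^*$-algebras, there are states $f_1,\dots,f_4$ with
$|\mathfrak b(x,z)|^2\le\|\mathfrak b\|^2(f_1(x^*x)+f_2(xx^*))(f_3(z^*z)+f_4(zz^*))$ \cite{Haa}.
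\item[(W)] Bounded operators from a $C^*$-algebra into the predual of a von Neumann algebra are weakly compact \cite[Theorem 4.2]{ADG}. A bounded $\sigma$-strong$^*$ null sequence tends to zero uniformly on weakly compact subsets of the predual \cite[Lemma III.5.5]{Tak}.
\item[(N)] A bounded multilinear form on a $C^*$-algebra has a unique separately normal extension to the bidual, and the extension has the same norm \cite[Theorem 2.3]{JKR}.
\end{itemize}

\subsection{Symmetric spaces}\label{s:sym}
Our terminology is that of \cite{HS,DP}. Let $\tau$ be a faithful normal semifinite trace on $\cM$. We write $\mu(\xi)$ for the singular value function, $S_0(\cM,\tau)$ for the $\tau$-compact operators (those with $\mu(t;\xi)\to0$ as $t\to\infty$), and $\cF$ for the ideal of elements of $\cM$ with $\tau$-finite support. A symmetric Banach space $E=E(\cM,\tau)$ is \emph{strongly symmetric} if its norm is monotone for submajorization. It has the \emph{Levi property} if every norm bounded increasing net in $E^+$ has a supremum in $E$. It has the \emph{Fatou property} if, in addition, the norms converge to the norm of the supremum.

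Throughout, $E\subset S_0(\cM,\tau)$ is strongly symmetric and has the Levi property. Its carrier projection is central. After cutting $\cM$ down by it, we have $L_1\cap L_\infty\subset E\subset L_1+L_\infty$, and $E$ equals its K\"othe bidual $E^{\times\times}$. The two norms are equivalent, and they are equal under the Fatou property (see \cite{DP} and \cite[Section 2.2 and Remark 4.7]{HS}). We use the norm of $E^{\times\times}$. Thus $\xi\in L_1+L_\infty$ lies in the unit ball of $E$ if and only if $|\tau(z\xi)|\le\|z\|_{E^\times}$ for all $z\in\cF$.

We work with the dual of a normed $\cB$-bimodule $\cD$ in one of two settings.
\begin{itemize}
\item[(P)] $\cD=\cB$ is a unital $C^*$-algebra. Here we agree that $\|z\|_1=\|z\|_2=0$.
\item[(S)] $\cB=\cM$, and $\cD=\cF$ carries the norm of $E^\times$. Here $E\subset\cD^*$ isometrically.
\end{itemize}
The actions on $\cD^*$ and on $\cB^*$ are $\ip{a\xi b}{z}=\ip{\xi}{bza}$. Other algebras act through a unital $*$-homomorphism into $\cB$, which is omitted from the notation.

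\begin{lemma}\label{coef}
{\rm(i)} There is $C_0$ such that for each $r>0$ and a suitable $C_r$,
\begin{equation}\label{tight}
\|z\|_\cD\le C_0\|z\|_\infty+C_r\|z\|_2+r\|z\|_1,\qquad z\in\cD .
\end{equation}
{\rm(ii)} In setting {\rm(S)} there is a contractive $\cM$-bimodule projection $\Pi:\cD^*\to E$.

\noindent{\rm(iii)} If $L$ is a bounded operator from a $C^*$-algebra into $E$ and $r>0$, there is $C$ such that $|\tau(zL(x))|\le\|x\|(r\|z\|_\infty+C\|z\|_1)$ for all $x$ and all $z\in\cF$.
\end{lemma}

\begin{proof}
(i) Only (S) needs proof. The projections $e$ with $\|e\|_E\le1/r$ have bounded traces. Otherwise $\tau(\mathbf 1)=\infty$ and all $\tau$-finite projections have norm at most $1/r$, so that $\mathbf 1\in E$, contrary to $E\subset S_0(\cM,\tau)$. Let $r<1$ and $\|\xi\|_E\le1$. Split $\xi$ along the spectral projections of $|\xi|$ for $(1,\infty)$, $(r,1]$ and $[0,r]$. The three parts are bounded by a constant $C_0$ in $L_1$, by a constant $C_r$ in $L_2$, and by $r$ in $L_\infty$, respectively.

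(ii) By (i) and the Hahn--Banach theorem, every $f\in\cD^*$ can be written as $f_1+\tau(\,\cdot\,c)$ with $f_1\in\cM^*$ and $c\in\cM$. Let $\Pi f\in L_1+L_\infty$ be the sum of $c$ and the normal part of $f_1$. Choose contractions $p_\alpha\in\cM$ converging weak$^*$ to the central projection of $\cM^{**}$ that supports $\cM_*$. Then $\tau(z\,\Pi f)=\lim_\alpha f(zp_\alpha)$. Hence $\Pi$ is well defined and contractive into $E$. By construction it is bimodular and fixes $E$.

(iii) There is $s>0$ such that $|\tau(zL(x))|\le r$ for all contractions $x,z$ for which the support of $z$ has trace at most $s$. If not, choose counterexamples $x_k,z_k$ for $s=2^{-k}$. All $z_k$ lie in $e\cM e$ for one $\tau$-finite projection $e$, and they tend to zero $\sigma$-strongly$^*$. This contradicts (W) for $x\mapsto eL(x)e\in L_1(e\cM e)$. For general $z$, split $z$ spectrally at the level $\|z\|_1/s$ and use $E\subset L_1+L_\infty$ for the lower part.
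\end{proof}

\subsection{Cochains}
Let $A$ be a unital $C^*$-algebra, $X$ a unital Banach $A$-bimodule and $\phi\in C^n(A,X)$. Define a multilinear map on the projective tensor product $A\widehat\otimes A$ by
\[
\phi[a_0\otimes b_0,\dots,a_n\otimes b_n]=a_0\,\phi(b_0a_1,\dots,b_{n-1}a_n)\,b_n .
\]
Inside square brackets, a unitary $g$ stands for $g\otimes g^*$. A \emph{difference} is a tensor $\delta=\frac12(g^+-g^-)$ with $g^\pm\in\cU(A)$, in this sense. The brackets of unitaries determine $\phi$, and $\phi[gg_0,\dots,gg_n]=g\phi[g_0,\dots,g_n]g^*$. If multiplication sends each tensor $t_j$ to $\mathbf 1$, then
\begin{equation}\label{hom}
(\partial\phi)[t_0,\dots,t_{n+1}]=\sum_j(-1)^j\phi[t_0,\dots,\widehat{t_j},\dots,t_{n+1}].
\end{equation}
For a nondecreasing map $f:\{0,\dots,n\}\to\{0,\dots,k\}$, the function $\phi[g_{f(0)},\dots,g_{f(n)}]$ of $g_0,\dots,g_k$ is the bracket of a $k$-cochain of norm at most $\|\phi\|$. We call that cochain a \emph{pullback} of $\phi$.

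Multiply tensors by $(a\otimes b)(c\otimes d)=ac\otimes db$. Let $R_j(t)\phi$ be the cochain obtained by multiplying the $j$-th entry of the bracket by $t$ on the right, and put $\phi^t=R_0(t)\cdots R_n(t)\phi$.

\begin{lemma}\label{homotopy}
Let $\phi\in C^n(A,X)$ be a cocycle, $n\ge1$.

{\rm(i)} If $t$ is a countable convex combination of tensors $s^*\otimes s$ with $s^*s=\mathbf 1$, then $\phi^t-\phi=\partial\psi$ with $\|\psi\|\le n\|\phi\|$.

{\rm(ii)} If $\phi[g,\delta_1,\dots,\delta_n]=0$ for all unitaries $g$ and differences $\delta_j$, then $\phi=\partial\psi$ with $\|\psi\|\le c_n\|\phi\|$, where $c_n$ depends only on $n$.
\end{lemma}

\begin{proof}
For (i) use \eqref{hom} and the prism operator
\[
\psi[g_0,\dots,g_{n-1}]=\sum_{j<n}(-1)^j\phi[g_0,\dots,g_j,g_jt,\dots,g_{n-1}t].
\]
For (ii), consider the map $p(g_0,\dots,g_k)=(g_0,g_1-g_0,\dots,g_k-g_{k-1})$, expanded multilinearly. It is the identity in degree zero. It is a chain map, because both of its composites with the boundary give $(g_1-g_0,\dots,g_k-g_{k-1})$. It involves only nondecreasing reindexings, and the standard simplices are acyclic. By the method of acyclic models, $p$ is homotopic to the identity through fixed integer combinations of nondecreasing reindexings. Since $\phi\circ p=0$, a fixed combination of pullbacks of $\phi$ is a primitive of $\phi$.
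\end{proof}

\section{Harmonic cochains}\label{s:diag}

Let $\cN$ be a von Neumann algebra of type II$_1$ with centre-valued trace $T$. By Dixmier's approximation theorem and a countable closing-off argument, each separable subset of $\cN$ lies in a separable unital $C^*$-subalgebra $A$ with the following properties:
\begin{itemize}
\item $T(A)\subset A$, and $T(A)$ is the closed span of its projections;
\item $T(a)\in\overline{\operatorname{conv}}\{uau^*:u\in\cU(A)\}$ for every $a\in A$;
\item $A$ contains a unital copy of $\mathbb M_k$ for every $k$.
\end{itemize}
Such an $A$ is fixed in this section and the next. We call $y\in A$ \emph{admissible} if $y=y^*=y^{-1}$ and $T(y)=0$. Admissible elements exist, since $\mathbb M_2\subset A$. Let $G$ be a countable dense subgroup of $\cU(A)$ containing the diagonal sign matrices of the chosen copies of $\mathbb M_k$. For a probability measure $\lambda$ on $G$ put $P_\lambda z=\int uzu^*\,d\lambda(u)$.

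The next lemma adapts a construction of Hartman and Kalantar \cite{HK}.

\begin{lemma}\label{measure}
There is a symmetric probability measure $\nu$ on $G$ of full support such that $\|P_\nu^ja-T(a)\|\to0$ for all $a\in A$.
\end{lemma}

\begin{proof}
The symmetric probability measures form a complete subset of $\ell_1(G)$, in which those of full support form a dense $G_\delta$. By Baire's theorem and separability, it suffices to show that for $a\in A\cap\ker T$ and $r>0$ the open set $\{\lambda:\|P^j_\lambda a\|<r\text{ for some }j\}$ is dense.

Given $\lambda_0$ and $0<\gamma<1$, choose $j$ with $(1-\gamma)^j\|a\|<r/2$. Repeated Dixmier averaging gives $\lambda_1$ with $\|P_{\lambda_1}P_{\lambda_0}^ia\|<r/2$ for all $i<j$. Convolving $\lambda_1$ on the left with its reflection makes it symmetric. Then $(1-\gamma)\lambda_0+\gamma\lambda_1$ belongs to the set.
\end{proof}

Put $\nu_K=\frac1K\sum_{j=1}^K\nu^{*j}$, so that $\nu*\nu_K=\nu_K*\nu$ is within $2/K$ of $\nu_K$. Limits in $K$ are weak$^*$ limits along a fixed free ultrafilter. We identify a measure $\lambda$ with the tensor $\int u\otimes u^*\,d\lambda$.

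A cochain $\phi\in C^n(A,\cD^*)$ is \emph{harmonic} if $R_j(\nu)\phi=\phi$ for $0\le j\le n$. For every cochain $\psi$, the pointwise limit $\lim_K\psi^{\nu_K}$ is harmonic. Let $\cT=\{f\circ T:f\in A^*\}$; this is the space of bounded traces on $A$. Consider the statement
\begin{itemize}
\item[(L$_k$)] every harmonic $\phi\in C^k(A,A^*)$ has the form $\phi(x_1,\dots,x_k)=x_1\cdots x_kf$ with $f\in\cT$.
\end{itemize}
Equivalently, a bounded form $\omega(x_0,\dots,x_k)$ equals $\omega(T(x_0\cdots x_k),\mathbf 1,\dots,\mathbf 1)$ whenever it is unchanged by the $\nu$-average of each substitution $(x_j,x_{j+1})\mapsto(x_ju,u^*x_{j+1})$, with indices read cyclically.

The martingale argument in the next proof is the one behind double ergodicity \cite{Kai,DaP}.

\begin{lemma}\label{low}
{\rm(i)} Statements {\rm(L$_0$)} and {\rm(L$_1$)} hold.

{\rm(ii)} Let $\mathfrak b$ be a bounded bilinear form on $A$ with $\int\mathfrak b(xu,u^*x')\,d\nu=\mathfrak b(x,x')$. Then
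\[
\lim_K\int\mathfrak b(xua,a'u^*x')\,d\nu_K(u)=\mathfrak b(xT(aa'),x')=\mathfrak b(x,T(aa')x').
\]

{\rm(iii)} For every bounded bilinear form $\mathfrak b$ on $A$ and $a\in A$, we have $\lim_K\int\mathfrak b(T(au),u^*)\,d\nu_K(u)=0$.
\end{lemma}

\begin{proof}
(i) Lemma \ref{measure} gives (L$_0$). Let $\omega$ be a form as in (L$_1$). Apply (G) under the integral in $\omega(x,x')=\iint\omega(uxw,w^*x'u^*)\,d\nu_K\,d\nu_K$. The Cauchy--Schwarz inequality and Lemma \ref{measure} show that $\omega$ is bounded for the $L_2$-norm of some tracial state. So $\omega(x,x')=(\Theta x\mid x'^*)$ for a bounded operator $\Theta$ on that $L_2$-space, and
\[
\Theta(x)=\int\Theta(xu)u^*\,d\nu=\int u^*\Theta(ux)\,d\nu .
\]
Let $w_j$ be the right random walk with law $\nu$. Then $\Theta(w_j)w_j^*$ is a bounded martingale in a Hilbert space, so its increments tend to zero in mean. Since $\nu$ has full support, $\E\|\Theta(w_jg)-\Theta(w_j)g\|\to0$ for each $g\in G$. But
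\[
\Theta(g)-\Theta(\mathbf 1)g=\E\,w_j^*\bigl(\Theta(w_jg)-\Theta(w_j)g\bigr).
\]
Hence $\Theta(x)=\Theta(\mathbf 1)x$, that is, $\omega(x,x')=\omega(\mathbf 1,xx')$. Now apply (L$_0$).

(ii) As a function of $(a,a')$, the limit satisfies the hypothesis of (L$_1$). So we may replace $(a,a')$ by $(T(aa'),\mathbf 1)$ or by $(\mathbf 1,T(aa'))$. The element $T(aa')$ commutes with $u$, and the two formulas follow.

(iii) Let $\|a\|\le1$. By (G) it suffices to show that $\|\int|T(au)|^2d\nu^{*j}\|\to0$. Let $\lambda$ be the law of a random sign matrix $\sum_i\pm e_{ii}\in\mathbb M_k$. For a contraction $a'$ we have $\|T(a'e_{ii})\|\le1/k$, and so $\int|T(a'w)|^2d\lambda(w)\le1/k$. Also $\nu\ge\gamma\lambda$ for some $\gamma>0$. Thus, apart from mass $(1-\gamma)^j$, the measure $\nu^{*j}$ is a mixture of two-sided translates of $\lambda$. The integral is therefore at most $1/k+(1-\gamma)^j$.
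\end{proof}

For a harmonic $\phi\in C^n(A,\cD^*)$ and unitaries $g_j$, write
\begin{equation}\label{string}
x_0\,|_{g_0}\,x_1\,|_{g_1}\cdots|_{g_n}\,x_{n+1}
=x_0g_0\,\phi(g_0^*x_1g_1,\dots,g_{n-1}^*x_ng_n)\,g_n^*x_{n+1}.
\end{equation}
The bars are the \emph{joints}, numbered $0,\dots,n$, and $g_j$ is the \emph{colour} of joint $j$. The places of the $x_j$ are the \emph{slots}. By Lemma \ref{low}(ii), elements of $T(A)$ pass through the joints.

A \emph{letter} is a unitary variable $u$ with an assigned colour $g\in\cU(A)$. For a bounded function $F$ of $u$, put
\[
\E_uF=\lim_K\int F(gwg^*)\,d\nu_K(w).
\]
A \emph{diagram} is an expression \eqref{string} in which the $x_j$ are words in letters and in constants from $A$, each letter occurring once as $u$ and once as $u^*$. The stretch between the two occurrences is the \emph{chord} of $u$. Two chords \emph{cross} if they overlap and neither contains the other. A \emph{value} of the diagram is obtained by applying all the $\E_u$ in some order.

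We use one of two hypotheses, each of which comes with a weak$^*$ closed subspace $\cY\subset\cD^*$.
\begin{itemize}
\item[(H1)] $\cD=A$, statement (L$_k$) holds for all $k<n$, and all constants equal one admissible $y$. Here $\cY=\cT+y\cT$, which is the annihilator of $\{\eta:T(\eta)=T(\eta y)=0\}$.
\item[(H2)] Statement (L$_k$) holds for all $k\le n+1$. Here $\cY=\{0\}$.
\end{itemize}

\begin{lemma}\label{diagram}
Assume {\rm(H1)} or {\rm(H2)}, and fix the order of averaging. The following hold modulo $\cY$.

{\rm(i)} If two chords cross, the value is zero.

{\rm(ii)} The value can depend on the colour of a letter only if its chord is maximal and contains a joint.

{\rm(iii)} Suppose that no chords cross and that each chord contains at most one joint. Let $c_u$ be the ordered product of the constants that lie in the chord of $u$ and in no smaller chord. Erase the maximal chords with their contents, and restore each erased joint with the colour of the maximal chord that contained it. The value is $\prod_uT(c_u)$ times the resulting expression. In particular, it does not depend on the order.
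\end{lemma}

\begin{proof}
We average the letters one at a time, with the remaining letters held fixed. At each stage the expression is a product of factors $T(\text{word})$ and one factor of the form \eqref{string}, unless rule (4) below has been used. There are four cases for the next letter $u$.

(1) \emph{The two occurrences lie in different factors.} One of them is under $T$, so the average is zero by Lemma \ref{low}(iii).

(2) \emph{They lie in the same factor, with no joint between them.} By Lemma \ref{measure}, the subword $ucu^*$ or $u^*cu$ is replaced by a new factor $T(c)$.

(3) \emph{They enclose $k\ge1$ joints, and either $k=1$ or {\rm(H2)} holds.} Absorb all colours into the words. For $z\in\cD$, the form
\[
(c_0,\dots,c_k)\mapsto\lim_K\int\ip{\,\cdots xwc_0\,|\,c_1\,|\cdots|\,c_kw^*x'\cdots}{z}\,d\nu_K(w)
\]
satisfies the hypothesis of (L$_k$). So the chord is replaced by a factor $T(c)$ and a single joint with the colour of $u$. Here $c$ is the enclosed word; all enclosed colours cancel in it. The cochain is replaced by the harmonic cochain given by
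\[
\lim_K\int\cdots xw\,|\,\mathbf 1\,|\cdots|\,w^*x'\cdots\,d\nu_K(w).
\]
This cochain depends on no colour, and it equals the old one if $k=1$.

(4) \emph{They enclose $k\ge2$ joints, and {\rm(H1)} holds.} Fix the contents of the chord. As a function of the entries outside the chord, the average has the form \eqref{string} for a harmonic cochain of degree $n-k+1<n$. So it equals the word outside the chord times an element $\xi\in\cT$, which depends boundedly and multilinearly on the contents.

Consider the letters averaged after this step. A letter with both occurrences in $\xi$ leaves $\xi$ in $\cT$. A letter with exactly one occurrence in $\xi$ gives zero by Lemma \ref{low}(iii), because $\xi=\xi\circ T$. All other letters fall under (1) or (2). The final value is a trace multiplied by a power of $y$, so it lies in $\cY$.

Under (H1), a diagram with a chord containing two joints thus has its value in $\cY$. In all other cases only (1)--(3) occur. If two chords cross, averaging the first separates the two ends of the second, and (1) gives zero. If no chords cross, (1) never occurs, and rules (2) and (3) give (ii) and (iii).
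\end{proof}

\section{A vanishing theorem for mixed differences}\label{s:van}

Let $n\ge2$ and let $\phi\in C^n(A,\cD^*)$ be harmonic. In setting (S) we assume that $\phi$ takes values in $E$. We choose a set $I$ of joints in one of three ways, and put $m=2|I|$.
\begin{itemize}
\item[(I)] $n$ is even and $I$ is the set of even joints, so $m=n+2$.
\item[(II)] $n$ is odd and $I$ is the set of odd joints, so $m=n+1$.
\item[(III)] $n$ is even and $I$ is the set of odd joints, so $m=n$. In this case we also assume that the bracket of $\phi$ vanishes when all its entries are differences.
\end{itemize}
The slots adjacent to the joints in $I$ are $m$ consecutive slots, which we call \emph{active}. They are separated by $m-1$ joints, and these include all of $I$.

Fix admissible elements $y_1,y_2$ and differences $\delta_j=\frac12(g_j^+-g_j^-)$ for $1\le j<m$. Write $\boldsymbol\delta=(\delta_1,\dots,\delta_{m-1})$, and let $\boldsymbol\delta'$ be the reversed tuple. For $p\in\{1,2\}$, $y=y_p$ and $W\in\cU(A)$, define
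\[
\begin{array}{lll}
\text{(I)}&F_p(W)=y\,\phi[\boldsymbol\delta],&F_{-p}(W)=\phi[\boldsymbol\delta']\,y;\\[2pt]
\text{(II)}&F_p(W)=y\,\phi[yW^*,\boldsymbol\delta],&F_{-p}(W)=\phi[W^*,\boldsymbol\delta']\,y;\\[2pt]
\text{(III)}&F_p(W)=y\,\phi[yW^*,\boldsymbol\delta,W^*],\quad&F_{-p}(W)=\phi[W^*,\boldsymbol\delta',yW^*]\,y.
\end{array}
\]
In case (III) we have $\phi[g,\boldsymbol\delta,g']=\phi[g,\boldsymbol\delta,\mathbf 1]+\phi[\mathbf 1,\boldsymbol\delta,g']-\phi[\mathbf 1,\boldsymbol\delta,\mathbf 1]$. Hence in all cases, for $p=\pm1,\pm2$,
\begin{equation}\label{split}
F_p(W)=W^*L_p(W)+L_p'(W^*)W,
\end{equation}
where $L_p,L_p'$ are bounded linear maps with $\int uL_p(u^*x)\,d\nu=L_p(x)$ and $\int L_p'(xu)u^*\,d\nu=L_p'(x)$. In setting (S) these maps take values in $E$.

\begin{proposition}\label{key}
Let $\eta_1,\eta_2\in\cD$. Assume one of the following.
\begin{itemize}
\item[(a)] {\rm(H1)} holds with $y=y_1=y_2$, and $\cY$ annihilates $\eta_1$ and $\eta_2$.
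\item[(b)] {\rm(H2)} holds, and either $m\ge4$ or $\eta_1y_1+\eta_2y_2=0$.
\end{itemize}
Then $\ip{F_1(\mathbf 1)}{\eta_1}+\ip{F_2(\mathbf 1)}{\eta_2}=0$.
\end{proposition}

The proof needs three lemmas. Let $\rho(v)=\prod_{j\in I}R_j(v)$. This is an isometric representation of $\cU(A)$ on $C^n(A,\cD^*)$. We have $\rho(e^{ia})=e^{iD(a)}$ for $a=a^*$, where
\[
D(a)=\sum_{j\in I}R_j(a\otimes\mathbf 1-\mathbf 1\otimes a).
\]
Thus $D(a)$ inserts $a$ next to a joint of $I$, with sign $+$ on its left and sign $-$ on its right. Let $\ev_W\psi$ be the bracket of $\psi$ with $\mathbf 1$ at the joints in $I$ and $W^*$ at the other joints. Then
\begin{equation}\label{ev}
\ev_W\rho(v)\psi=v\,(\ev_{Wv}\psi)\,v^* .
\end{equation}

Let $w_1,\dots,w_k$, $k\ge1$, be words in $y_1,y_2$ and in letters, each letter occurring in total once as $u$ and once as $u^*$. The result of averaging $D(w_1)\cdots D(w_k)$ over its letters is called a \emph{diagram operator}. Since $D(a)$ is weak$^*$ continuous, a product of diagram operators is again a diagram operator.

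For signs $\sigma_j=\pm1$, give the letter $u_j$ the colour $g_j^{\sigma_j}$. For $p\in\{1,2\}$ put
\[
a_1=y_pu_1,\qquad a_j=u_{j-1}^*u_j\quad(1<j<m),\qquad a_m=u_{m-1}^*,
\]
\[
\ell_p=\frac{i^m}{2^{m-1}m!}\sum_{\sigma}\sum_{\pi\in\mathfrak S_m}\sigma_1\cdots\sigma_{m-1}\,\E_{u_1}\cdots\E_{u_{m-1}}D(a_{\pi(1)})\cdots D(a_{\pi(m)}).
\]
Define $\ell_{-p}$ in the same way, with $a_j^*$ in place of $a_j$.

\begin{lemma}\label{chain}
Assume {\rm(H1)} with $y=y_1=y_2$, or assume {\rm(H2)}. For $p=\pm1,\pm2$ and $V,W\in\cU(A)$, we have $\ev_W\ell_p\rho(V)\phi\in F_p(W)+\cY$. For every diagram operator $\Gamma$, we have $\ev_W\ell_p\Gamma\phi\in\cY$.
\end{lemma}

\begin{proof}
Both expressions are signed sums of values of diagrams whose words lie in the active slots. We work modulo $\cY$. By Lemma \ref{diagram}(i),(ii), the sum over $\sigma$ removes a diagram unless no chords cross and each of $u_1,\dots,u_{m-1}$ has a maximal chord containing a joint. Only $m-1$ joints are available. So in a surviving diagram each of these chords contains exactly one joint, and every other chord contains at most one. Lemma \ref{diagram}(iii) now shows that both expressions are independent of the order of averaging.

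Consider the first expression, with $p>0$. In a surviving diagram, $a_j$ and $a_{j+1}$ lie in adjacent slots, and the joints separating them are distinct for distinct $j$. So $a_1,\dots,a_m$ fill the active slots in increasing or in decreasing order. In decreasing order either two chords cross or $c_{u_1}=y_p$, and the value is zero. In increasing order the sign is $(-1)^{m/2}=i^{-m}$ for every $\pi$. The colour $V$ disappears, and the sum over $\sigma$ gives $F_p(W)$. The case $p<0$ is the mirror image.

In the second expression, average $u_1,\dots,u_{m-1}$ first. It is then enough to show that $\ev_W\ell_pD(w_1)\cdots D(w_k)\phi\in\cY$ for fixed $w_j\in A$. By linearity we may take the $w_j$ self-adjoint. Apply the first assertion to $V=e^{it_1w_1}\cdots e^{it_kw_k}$, and differentiate in $t_1,\dots,t_k$ at zero.
\end{proof}

The formula for $\ell_p$ also makes sense on $\cB^*$, with $\rho(v)f=vfv^*$ and $D(a)f=af-fa$. Put $Qf=\lim_K\int ufu^*\,d\nu_K$. This is a contractive projection of $\cB^*$ onto its harmonic elements. Write $\eta_{-p}=\eta_p^*$ and
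\[
Jf=\sum_{p=\pm1,\pm2}\bigl(\eta_p\,(\ell_pf)+(\ell_pf)\,\eta_p\bigr).
\]

\begin{lemma}\label{drift}
Under {\rm(a)} or {\rm(b)}, we have $QJf=0$ for every harmonic state $f$ of $\cB$.
\end{lemma}

\begin{proof}
The $0$-cochain $f$ satisfies (H2) and has a single joint. The argument of Lemma \ref{chain} gives $\ell_pf=0$ if $m\ge4$. If $m=2$, it gives $\ell_pf=y_pf'$ and $\ell_{-p}f=f'y_p$ for $p=1,2$, where $f'=f[\delta_1]$. Under (a) the state $f$ is a trace, so $f'=0$.

It remains to treat $m=2$ and $k_1+k_2=0$, where $k_p=\eta_py_p$. Then
\[
Jf=\sum_{p=1,2}y_p\,(f'k_p+k_p^*f')\,y_p .
\]
So it suffices to prove that $Q(y\xi y)=Q\xi$ for admissible $y$ and for $\xi=afb$ or $\xi=bfa$, where $a\in A$ and $b\in\cB$. Let $z\in\cB$ and $z_K=P_{\nu_K}z$. Since $f$ is harmonic,
\[
\int f(|u^*z_Ku-z_K|^2)\,d\nu(u)=2\operatorname{Re}f\bigl(z_K^*(z_K-P_\nu z_K)\bigr)\to0 .
\]
Hence $f(|[z_K,x]|^2)\to0$ for all $x\in G$, and so for all $x\in A$. As $[z_K,y]a=[z_K,ya]-y[z_K,a]$, we get $f(b(yz_Ky-z_K)a)\to0$. This is the claim for $\xi=afb$. The other case follows by taking adjoints.
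\end{proof}

We now construct a random unitary $v$, depending on $\e>0$ and $d\in\mathbb N$. Choose independently and uniformly an index $p\in\{1,2\}$, signs $\sigma_1,\dots,\sigma_{m-1}$, and fourth roots of unity $\zeta_1,\dots,\zeta_m$ and $\theta_{jr}$, where $0\le j<m$ and $1\le r\le d$. Take letters $u_{jr}$, of colour $\mathbf 1$ if $j=0$ and of colour $g_j^{\sigma_j}$ otherwise. Put $s_j=d^{-1/2}\sum_r\theta_{jr}u_{jr}$. Let $b_j$ be the word $a_j$ with $s_1,\dots,s_{m-1}$ in place of $u_1,\dots,u_{m-1}$. Set
\[
v=e^{iH},\qquad H=\e(s_0+s_0^*)+\e^2\sum_{j=1}^m(\zeta_jb_j+\bar\zeta_jb_j^*),\qquad
\chi=\bar\zeta_1\cdots\bar\zeta_m\,\sigma_1\cdots\sigma_{m-1}.
\]
Let $\E$ be the composite of the $\E_{u_{jr}}$, written in lexicographic order, followed by the average over the finitely many other choices. It is a positive unital functional on bounded functions.

The next lemma applies to the two representations $\rho$ above, and also to the representation $(\rho(v)\mathfrak b)(x,x')=\mathfrak b(v^*x,x'v)$ on bounded bilinear forms.

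\begin{lemma}\label{expand}
Let $S=\E\rho(v)$, which is a contraction. For small $\e$, the following hold in operator norm, with constants independent of $d$.

{\rm(i)} $S=1-\e^2\,\E_uD(u)D(u^*)+O(\e^3)$, where $u$ has colour $\mathbf 1$.

{\rm(ii)} Conditionally on $p$, we have $\E\chi\rho(v)=\e^{2m}(\ell_p+O(\e))$ and $\E\bar\chi\rho(v)=\e^{2m}(\ell_{-p}+O(\e))$.

{\rm(iii)} $S=S_1+O(1/d)$, where $S_1-1$ lies in the closed span of the diagram operators.
\end{lemma}

\begin{proof}
Expand $\rho(v)=\sum_ki^kD(H)^k/k!$. The power $D(H)^k$ is a sum of $(2m+2)^k$ monomials. Each has degree at least $k$ in $\e$ and contains at most $2k$ symbols $s_j,s_j^*$. Expand these symbols into letters and average over $\theta$. A term survives only if every letter occurs an even number of times.

Suppose that the monomial has $2q$ symbols. Then at most $2^qq!\,d^q$ terms survive, and each has weight $d^{-q}$. At most $2^qq!\,q^2d^{q-1}$ of them contain some letter more than twice. In the remaining terms each letter occurs once as $u$ and once as $u^*$, because $\theta_{jr}^2$ has mean zero.

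Since $q\le k$, the $k$-th term of the averaged series has norm at most $(C\e)^k$, and its part with repeated letters has norm at most $k^2(C\e)^k/d$. This proves (iii). It also shows that the averages are power series in $\e$ whose coefficients grow at most geometrically, uniformly in $d$. The terms of order at most two give (i). After multiplication by $\chi$, the lowest terms that survive the average over $\zeta$ contain each $b_j$ exactly once and nothing else. Their sum is $\e^{2m}\ell_p$. The case of $\bar\chi$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We may assume that $\|\phi\|\le1$ and $\|\eta_p\|_\infty\le\frac12$. Sums over $p$ below run over $\pm1,\pm2$. We shall prove that
\[
\Xi:=\tfrac12\sum_p\ip{F_p(\mathbf 1)}{\eta_p}=0 .
\]
Applying this also to $i\eta_1,i\eta_2$ then gives the proposition.

Fix $\kappa>0$. For $N\in\mathbb N$ put $t=\kappa/(N\e^{2m})$. We let $d\to\infty$, then $N\to\infty$, and then $\e\to0$. The symbol $o(1)$ refers to this iterated limit and is uniform in $k\le N$. Constants $C$ do not depend on $d,N,\e$. Note that $Nt^2\to0$ as $N\to\infty$.

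\emph{Step 1: the test elements.} Put $h=\chi\eta_p+\bar\chi\eta_p^*$, where $p$ is the random index. It is a self-adjoint contraction with mean zero. Take independent copies $(v_k,h_k)$, $0\le k<N$, of $(v,h)$. From now on $\E$ denotes the iterated mean, in which later copies are averaged first. With $\lambda=(1+2t^2)^{-1}$, define $W_0=\mathbf 1$, $Y_0=0$ and
\[
W_{k+1}=W_kv_k,\qquad Y_{k+1}=\lambda\,v_k^*\bigl(Y_k+t(h_k-Y_kh_kY_k)\bigr)v_k,\qquad Z_k=W_kY_kW_k^* .
\]
This discrete M\"obius flow plays the role of a Riesz product. Each $Y_k\in\cD$ is a self-adjoint contraction. Indeed, if $Y$ is one and $c_\pm=\mathbf 1\pm\frac t2(\mathbf 1\mp Y)h$, then
\[
\mathbf 1\pm\bigl(Y+t(h-YhY)\bigr)\ge c_\pm(\mathbf 1\pm Y)c_\pm^*-2t^2\ge-2t^2 .
\]
The element $\lambda^{-1}Z_{k+1}-Z_k=tW_k(h_k-Y_kh_kY_k)W_k^*$ has mean zero given the earlier copies. Hence, for every state $f$ of $\cB$,
\begin{equation}\label{mart}
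\E f(Z_k^2)\le4Nt^2,\qquad\E\|Y_k\|_2^2\le CNt^2,\qquad\|Y_k\|_1\le CNt=C\kappa\e^{-2m}.
\end{equation}
Use \eqref{tight}, and let $r\to0$ after $N\to\infty$. This gives
\begin{equation}\label{bound}
\E\|Y_N\|_\cD\le C_0+o(1).
\end{equation}

\emph{Step 2: $q_k:=\sup_f\E f(Y_k^2)=o(1)$, where $f$ runs over the states of $\cB$.} In this step $S$ acts on $\cB^*$. Lemma \ref{expand}(i) reads $S=1+2\e^2(Q-1)+O(\e^3)$. With $l=\lceil\e^{-5/2}\rceil$ it follows that
\begin{equation}\label{mix}
\|S^l-Q\|\le C\sqrt\e .
\end{equation}
Fix $f$ and $k$, and put $f_j=S^{k-j}f$. Then $\E f(Y_k^2)$ is the sum over $j<k$ of $\E f_{j+1}(Y_{j+1}^2)-\E f_j(Y_j^2)$. By Lemma \ref{expand}(ii), this increment equals
\[
\frac{\kappa}{2N}\Bigl(\E\ip{Jf_{j+1}}{Y_j}-\sum_p\E\ip{\ell_pf_{j+1}}{Y_j(Y_j\eta_p+\eta_pY_j)Y_j}+O(\e)\Bigr)+O(t^2).
\]
The functionals $\ell_pf_{j+1}$ are bounded and not random. Writing them as combinations of states shows that the sum over $p$ has modulus at most $Cq_j$.

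Let $l\le j<k-l$. By \eqref{mix}, $f_{j+1}$ is within $C\sqrt\e$ of a harmonic state. Lemma \ref{drift} and \eqref{mix} then give $\|S^lJf_{j+1}\|\le C\sqrt\e$. Since $Y_{i+1}=v_i^*Y_iv_i+O(t)$, we obtain
\[
\E\ip{Jf_{j+1}}{Y_j}=\E\ip{S^lJf_{j+1}}{Y_{j-l}}+O(lt)=o(1).
\]
The other indices $j$ contribute $O(\kappa l/N)$ in total. Therefore $q_k\le\frac{C\kappa}N\sum_{j<k}q_j+o(1)$, and Gronwall's inequality gives $q_k=o(1)$.

\emph{Step 3: the correction terms.} From now on $S$ and $S_1$ act on cochains. For large $d$ we have $\|S_1^j\|\le2$ for all $j\le N$. By Lemmas \ref{chain} and \ref{expand}(iii),
\[
\omega_{p,j}(W):=\ev_W\ell_pS_1^j\phi-F_p(W)\in\cY .
\]
In particular, $\omega_{p,j}(W)$ annihilates $\eta_p$. We claim that, uniformly in $j\le N$,
\begin{equation}\label{corr}
\E\,|\ip{F_p(W_k)+\omega_{p,j}(W_k)}{Y_k\eta_pY_k}|=o(1).
\end{equation}

By \eqref{split}, the contribution of $F_p$ is
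\[
\ip{L_p(W_k)}{Y_k\eta_pY_kW_k^*}+\ip{L_p'(W_k^*)}{W_kY_k\eta_pY_k}.
\]
Each of the two test elements $z$ satisfies $z^*z+zz^*\le Y_k^2+Z_k^2$, $\|z\|_\infty\le1$ and $\|z\|_1\le\|Y_k\|_2^2$. In setting (P), apply (G), Step 2 and \eqref{mart}. In setting (S), apply Lemma \ref{coef}(iii) and \eqref{mart}.

The term $\omega=\omega_{p,j}(W)$ can be nonzero only under (a). In that case put $\varrho(e)=\|e\phi\|$ for projections $e\in T(A)$. We have $e\phi(x_1,\dots,x_n)=\phi(ex_1,\dots,ex_n)$, and the norm of $A^*$ is additive over central summands. So $\varrho$ is additive, and it extends to a positive functional on $T(A)$.

The linear map $\phi\mapsto\omega$ has norm at most $C$ and commutes with multiplication by $e$. Hence $\|e\omega\|\le C\varrho(e)$. As $\omega\in\cY$, we have $\omega(z)=\omega(T(z))+\omega(T(zy)y)$, and so $|\omega(z)|\le C\varrho(|T(z)|+|T(zy)|)$. For $z=Y_k\eta_pY_k$ this is at most $C\varrho(T(Y_k^2))$. Step 2 now completes the proof of \eqref{corr}.

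\emph{Step 4: summation.} By \eqref{split}, the function $\Xi(W)=\frac12\sum_p\ip{F_p(W)}{\eta_p}$ equals $\mathfrak b(W^*,W)$ for a form $\mathfrak b$ as in Lemma \ref{low}(ii). That lemma and Lemma \ref{expand}(i) give, for fixed $W$,
\[
\E\,\Xi(Wv)=\Xi(W)+2\e^2(\Xi-\Xi(W))+O(\e^3).
\]
By induction, $\E\,\Xi(W_k)=\Xi+O(\e)$ for all $k$.

Put $G_k=\E\ip{\ev_{W_k}S^{N-k}\phi}{Y_k}$, so that $G_0=0$. By \eqref{ev}, Lemma \ref{expand}(ii),(iii) and Step 3,
\begin{align*}
\lambda^{-1}G_{k+1}-G_k&=t\,\E\ip{\ev_{W_k}\rho(v_k)S^{N-k-1}\phi}{h_k-Y_kh_kY_k}\\
&=\frac\kappa N\Bigl(\frac12\sum_p\E\ip{\ev_{W_k}\ell_pS_1^{N-k-1}\phi}{\eta_p-Y_k\eta_pY_k}+o(1)\Bigr)
=\frac\kappa N\bigl(\Xi+o(1)\bigr).
\end{align*}
Since $\lambda^N\to1$, it follows that $G_N=\kappa\Xi+o(1)$. On the other hand, $|G_N|\le C_0+o(1)$ by \eqref{bound}. Thus $\kappa|\Xi|\le C_0$ for every $\kappa>0$, and so $\Xi=0$.
\end{proof}

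The next lemma passes from admissible elements to all of $A$.

\begin{lemma}\label{mult}
Let $L:A\to\cD^*$ be bounded and linear, with $\int uL(u^*x)\,d\nu=L(x)$. Suppose that either

{\rm(i)} $yL(y)$ is the same for all admissible $y$, or

{\rm(ii)} $\cD=A$ and $L(y)\in\cT+y\cT$ for all admissible $y$.

\noindent Then $L(x)=xL(\mathbf 1)$ for all $x\in A$. In case {\rm(ii)}, also $L(\mathbf 1)\in\cT$.
\end{lemma}

\begin{proof}
Write $L(y)=\alpha_y+y\beta_y$. In case (i) take $\alpha_y=0$ and $\beta_y=yL(y)$. In case (ii) take $\alpha_y=L(y)\circ T$ and $\beta_y=(yL(y))\circ T$. Fix $y$, differentiate along $e^{isa}ye^{-isa}$ for self-adjoint $a$, and extend linearly. This gives
\[
L([a,y])=[a,y]\beta_y+\alpha(a)+y\alpha'(a),\qquad a\in A.
\]
Here $\alpha,\alpha'$ vanish in case (i), and they are bounded linear maps into $\cT$ in case (ii).

Take $a=u^*xy$, so that $[a,y]=u^*x-yu^*xy$. Multiply by $u$ on the left and apply $\lim_K\int d\nu_K(u)$. Since $T(y)=0$, the terms $uL(yu^*xy)$ and $uyu^*xy\beta_y$ disappear, by Lemmas \ref{low}(ii) and \ref{measure}. The terms with $\alpha$ and $\alpha'$ disappear by Lemma \ref{low}(iii). What remains is $L(x)=x\beta_y$.
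\end{proof}

For harmonic $\phi$, the maps $L(x)=\phi[\mathbf 1\otimes x,t_1,\dots,t_n]$ satisfy the averaging condition of Lemma \ref{mult}, and $\phi[g,t_1,\dots,t_n]=gL(g^*)$.

\begin{theorem}\label{liouville}
Statement {\rm(L$_n$)} holds for every $n$.
\end{theorem}

\begin{proof}
We use induction, starting from Lemma \ref{low}(i). Let $n\ge2$ and let $\phi\in C^n(A,A^*)$ be harmonic. Proposition \ref{key}(a) gives $F_1(\mathbf 1)\in\cT+y\cT$ for every admissible $y$ and every $\boldsymbol\delta$.

If $n$ is odd, case (II) and Lemma \ref{mult} give $\phi[g,\boldsymbol\delta]\in\cT$. Thus
\begin{equation}\label{odd}
\phi[g_0,g_1-g_0,\dots,g_n-g_{n-1}]\in\cT .
\end{equation}

Let $n$ be even. Case (I) and Lemma \ref{mult}, applied to $x\mapsto x\phi[\boldsymbol\delta]$, show that all brackets of $n+1$ differences lie in $\cT$. So Lemma \ref{mult} applies to
\[
x\mapsto\phi[\mathbf 1\otimes x,\delta_1,\dots,\delta_n]-x\,\phi[\mathbf 1,\delta_1,\dots,\delta_n].
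\]
This map vanishes at $\mathbf 1$, hence everywhere. Thus all brackets of $n+1$ differences vanish, and case (III) is available. Together with Lemma \ref{mult}, it shows that $\phi[g,\delta_1,\dots,\delta_{n-1},\mathbf 1]$ does not depend on $g$. Thus
\begin{equation}\label{even}
\phi[g_0-g_1,\dots,g_{n-1}-g_n,g_n]=0 .
\end{equation}

Expand \eqref{odd} or \eqref{even}. Modulo $\cT$, this expresses $\phi[g_0,\dots,g_n]$ as a signed sum of pullbacks, each involving at most $n$ of the $g_j$. Replace each $g_j$ by $g_jw_j$, integrate the $w_j$ independently against $\nu_K$, and take the limit in $K$. The bracket of $\phi$ is unchanged. Each pullback becomes a harmonic cochain of degree less than $n$, whose bracket lies in $\cT$ by induction. So $\phi[g_0,\dots,g_n]\in\cT$ for all $g_j$.

By Lemma \ref{mult}, this bracket does not depend on $g_0$. It is therefore the bracket of a harmonic $(n-1)$-cochain in $g_1,\dots,g_n$. By (L$_{n-1}$) it is a constant element of $\cT$, which proves (L$_n$).
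\end{proof}

\begin{corollary}\label{harm}
Let $n\ge2$ and let $\phi\in C^n(A,\cD^*)$ be a harmonic cocycle, with values in $E$ in setting {\rm(S)}. Then $\phi[g,\delta_1,\dots,\delta_n]=0$ for all unitaries $g$ and differences $\delta_j$.
\end{corollary}

\begin{proof}
By \eqref{hom}, $\phi[g,\delta_1,\dots,\delta_n]=(-1)^n\phi[\delta_1,\dots,\delta_n,\mathbf 1]$ for every $g$. In particular, all brackets of $n+1$ differences vanish. Hypothesis (H2) holds by Theorem \ref{liouville}.

If $n$ is odd, then $m\ge4$ in case (II), and Proposition \ref{key}(b) gives $\phi[y,\delta_1,\dots,\delta_n]=0$.

If $n$ is even, use case (III) with $\eta_1=\eta y_1$ and $\eta_2=-\eta y_2$, where $\eta\in\cD$ is arbitrary. It shows that $L(x)=\phi[\mathbf 1\otimes x,\delta_2,\dots,\delta_n,\mathbf 1]$ satisfies $y_1L(y_1)=y_2L(y_2)$. By Lemma \ref{mult}, $\phi[\delta_1,\dots,\delta_n,\mathbf 1]=0$.
\end{proof}

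\section{Main results}\label{s:main}

\begin{theorem}\label{main}
Let $\cA$ be a $C^*$-subalgebra of a von Neumann algebra $\cM$. Let $X$ be one of the following.
\begin{enumerate}
\item A strongly symmetric space $E(\cM,\tau)\subset S_0(\cM,\tau)$ with the Levi property, where $\tau$ is a faithful normal semifinite trace on $\cM$.
\item The predual $\cM_*$, where $\cM$ is arbitrary.
\end{enumerate}
Then $H^n(\cA,X)=0$ for every $n\ge1$. If $X$ has the Fatou property or $X=\cM_*$, then every $n$-cocycle $\phi$ equals $\partial\psi$ with $\|\psi\|\le C_n\|\phi\|$, where $C_n$ depends only on $n$.
\end{theorem}

\begin{proof}
The case $n=1$ is \cite[Theorem 4.8]{HS} and \cite[Corollary C]{BGM}. Let $n\ge2$, and normalize $E$ as in Section \ref{s:sym}. We use setting (S) in case (1), and setting (P) with $\cB=\cM$ in case (2). Let $\Pi:\cD^*\to X$ be the projection of Lemma \ref{coef}(ii) or the projection onto the normal part, respectively.

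For a bounded net in $X$ and an ultrafilter, let $\Lim$ be the weak$^*$ limit followed by $\Pi$. This operation is linear, contractive and bimodular, so it commutes with $\partial$. Every primitive constructed below has norm at most a constant depending on $n$ times $\|\phi\|$. The first three steps are versions of standard arguments from \cite{JKR,CS}.

\emph{Passage to a von Neumann algebra.} Adjoin a new unit to $\cA$, acting as $\mathbf 1$. Extend $\phi$ so that it vanishes whenever an argument is this unit; it remains a cocycle. Let $\cN$ be the bidual of the unitization. It acts through a normal unital homomorphism into $\cM$.

By (N), $\phi$ extends to a separately weak$^*$ continuous map $\bar\phi:\cN^n\to\cD^*$. Fix $z\in\cD$. Applying (W) to one variable at a time shows that the functionals $x\mapsto\ip{\bar\phi(a_1,\dots,a_n)}{zx}$ and $x\mapsto\ip{\bar\phi(a_1,\dots,a_n)}{xz}$ are normal on $\cM$. So $\ip{\partial\bar\phi}{z}$ is separately normal, and hence zero. Thus $\Pi\bar\phi\in C^n(\cN,X)$ is a cocycle extending $\phi$. We denote it again by $\phi$.

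Let $e_1,e_2,e_3$ be the units of the finite type I, properly infinite and type II$_1$ summands of $\cN$. Apply Lemma \ref{homotopy}(i) to the uniform measure on the group $\{\pm e_1\pm e_2\pm e_3\}$. We may then assume that
\[
\phi(x_1,\dots,x_n)=\sum_ie_i\,\phi(e_ix_1,\dots,e_ix_n)\,e_i .
\]
The corners $e_iXe_i$ are spaces of the same kind as $X$. So it suffices to treat the three types separately.

\emph{Finite type I.} There is a directed family of finite-dimensional unital subalgebras $B\subset\cN$, and there are central projections $e\uparrow\mathbf 1$, such that the norm closure of $\bigcup B$ contains each $\cN e$. Put
\[
\psi_B(x_2,\dots,x_n)=\int_{\cU(B)}u^*\phi(u,x_2,\dots,x_n)\,du .
\]
The cocycle identity shows that $\partial\psi_B$ agrees with $\phi$ when the first argument lies in $B$. Hence $\phi'=\phi-\partial\Lim_B\psi_B$ vanishes when its first argument lies in $\cN e$. Evaluating $\partial\phi'=0$ at $(e,x_1,\dots,x_n)$ gives $e\phi'=0$. Therefore $\phi'=0$.

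\emph{Properly infinite type.} Choose isometries $s_1,\dots,s_k\in\cN$ with $\sum s_is_i^*=\mathbf 1$. Let $t$ be the uniform measure on a finite unitary group that spans the matrix algebra generated by the $s_is_j^*$. Put $\phi_k=(\phi^t)^{s_1^*\otimes s_1}$. By Lemma \ref{homotopy}(i), $\phi-\phi_k=\partial\psi_k$ with $\|\psi_k\|\le2n\|\phi\|$.

The elements $s_is_j^*$ pass through all joints of $\phi^t$. With $\vartheta(x)=\sum s_ixs_i^*$, this gives
\[
k\ip{\phi_k(x_1,\dots,x_n)}{z}=\ip{\phi^t(\vartheta x_1,\dots,\vartheta x_n)}{\vartheta z}.
\]
By \eqref{tight}, $\|\vartheta z\|_\cD\le C_0\|z\|_\infty+C_r\sqrt k\,\|z\|_2+rk\|z\|_1$ for every $r>0$. So $\phi_k\to0$ pointwise in the weak$^*$ topology, and $\phi=\partial\Lim_k\psi_k$.

\emph{Type II$_1$.} Restrict $\phi$ to a subalgebra $A$ as in Section \ref{s:diag}. By Lemma \ref{homotopy}(i), it is cohomologous to the harmonic $X$-valued cocycle $\Lim_K\phi^{\nu_K}$. By Corollary \ref{harm} and Lemma \ref{homotopy}(ii), that cocycle is a coboundary. So $\phi=\partial\psi_A$ on $A$, with $\|\psi_A\|\le(n+c_n)\|\phi\|$. The algebras $A$ form a directed family with union $\cN$, and $\Lim_A\psi_A$ is the required primitive.
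\end{proof}

Combining Theorem \ref{main} with the outer derivations constructed in \cite{HS}, we see that a single commutative condition governs the vanishing of all the cohomology.

\begin{corollary}
For a symmetric function space $E(0,\infty)\subset S_0(0,\infty)$, the following are equivalent:
\begin{enumerate}
\item $H^n(\cA,E(\cM,\tau))=0$ for all $n\ge1$, all semifinite $(\cM,\tau)$ and all $C^*$-subalgebras $\cA\subset\cM$;
\item $E(0,\infty)$ has the Levi property.
\end{enumerate}
\end{corollary}

\begin{proof}
Under (2), the space $E(\cM,\tau)$ has an equivalent strongly symmetric norm with the Fatou property \cite[Section 4]{HS}, so Theorem \ref{main} applies. The converse follows from the case $n=1$, by \cite[Corollary 5.4]{HS}.
\end{proof}

Taking $\cM=\cB^{**}$ in Theorem \ref{main}(2) gives the next statement. Its case $\cB=\cA$ contains the results of \cite{CS} mentioned in the introduction.

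\begin{corollary}
For every inclusion $\cA\subset\cB$ of $C^*$-algebras, $H^n(\cA,\cB^*)=0$ for all $n\ge1$.
\end{corollary}

If $\tau$ is finite, we may take $E(\cM,\tau)=\cM$. For $\cA=\cM$ and $n\ge2$, the following statement is due to \cite{OAI}.

\begin{corollary}
If $\cM$ has a faithful normal tracial state, then $H^n(\cA,\cM)=0$ for every $C^*$-subalgebra $\cA\subset\cM$ and all $n\ge1$.
\end{corollary}

\begin{remark}\rm
The hypothesis of $\tau$-compactness cannot be removed from Theorem \ref{main}(1). If $\cM$ is a non-injective II$_\infty$ factor, then $H^1(\cA,\cM)\ne0$ for some $C^*$-subalgebra $\cA$, by \cite[Theorem 13.4]{PR}. We do not know whether the Levi property is necessary for vanishing in a single degree $n\ge2$. Our proof relies on convex averaging, so it does not cover the non-locally convex spaces of \cite{GHXZ}.
\end{remark}

\end{document}
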